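\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^N_+}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title[Classification of solutions in the half-space]{Classification of solutions to $-\Delta u=f(u)$ in the half-space without growth conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every dimension, the positive solutions to $-\Delta u=f(u)$ in the half-space that vanish on the boundary and are bounded on strips: all of them are one-dimensional. The nonlinearity may be singular at zero and may change sign. At infinity it is enough that it keeps one sign. No bound is imposed on the growth of $f$, of the solution, or of its gradient.
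\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the problem
\begin{equation}\tag{$\mathcal P_f$}\label{P}
\begin{cases}
-\Delta u=f(u)&\text{in }\Rn,\\
u>0&\text{in }\Rn,\\
u=0&\text{on }\partial\Rn,
\end{cases}
\end{equation}
where $N\ge2$, $\Rn=\{(x',x_N):x_N>0\}$, and $f:(0,\infty)\to\R$ is locally Lipschitz and possibly singular at zero. Solutions belong to $C^2(\Rn)\cap C^0(\overline{\Rn})$.

For $f(t)=t^{-\gamma}$ with $\gamma>1$, Montoro, Muglia and Sciunzi \cite{MMS1} proved that the solutions that are bounded near the boundary depend only on $x_N$, and listed them. Their proof rests on two features of the pure power: it is decreasing, and it forces the solutions to grow at most linearly. Both can be lost for $t^{-\gamma}+g(t)$. We show that neither is needed. Our only hypothesis on the solution is

\medskip
\noindent{\bf(hp)} $u$ is bounded on $\{0<x_N<b\}$ for every $b>0$.
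\medskip

\noindent At zero we always assume one of the following:
\begin{itemize}
\item[(S)] $f'$ is bounded above in $(0,1)$ and $f(0^+)\in(0,+\infty]$;
\item[(R)] $f$ is Lipschitz in $(0,1)$ and $f(0^+)=0$.
\end{itemize}
Set $F(t)=\int_1^tf$ and $F^*=\sup_{(0,\infty)}F$. At infinity we assume that, for some $C>0$, one of the following holds:
\begin{itemize}
\item[(A)] $F^*=+\infty$ and $f(t)\ge-Ct$ for $t\ge1$;
\item[(B)] $F^*<+\infty$, $\int_1^\infty(f(t)-Ct)^+dt<\infty$, and $W:=1+F^*-F$ satisfies $W(t_1)\le CW(t_2)$ for $1\le t_1\le t_2$.
\end{itemize}
\emph{Every $f$ that does not change sign near $+\infty$ satisfies {\rm(A)} or {\rm(B)}, whatever its growth.} Indeed, (B) holds if $f\le0$ near infinity, or if $f\ge0$ is integrable there, and (A) holds otherwise. Oscillating functions such as $t^{-\gamma}+\sin t$ are also allowed.

For $E>F(0^+)$ let $\mu_E=\inf\{t>0:F(t)\ge E\}\in(0,+\infty]$ and
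\[
H_E(t)=\int_0^t\frac{d\tau}{\sqrt{2(E-F(\tau))}},\qquad 0\le t<\mu_E .
\]
We call $E$ \emph{admissible} if $H_E$ is unbounded, and then we set $\phi_E=H_E^{-1}$.

\begin{thm}\label{main}
Let $N\ge2$. Let $f$ satisfy {\rm(S)} or {\rm(R)}, and assume that $f$ does not change sign near $+\infty$ or, more generally, satisfies {\rm(A)} or {\rm(B)}. Then every solution of \eqref{P} satisfying {\bf(hp)} depends only on $x_N$. These solutions are exactly the functions
\[
u(x)=\phi_E(x_N),\qquad E\text{ admissible}.
\]
\end{thm}

For example, the theorem covers $t^{-\gamma}+g(t)$ for every $\gamma>0$ and every polynomial $g$. It also covers $t^{-\gamma}-t\log^2(2+t)$, whose unbounded solutions grow like double exponentials. The following model shows that boundedness on strips cannot simply be dropped.

\begin{cor}\label{model}
Let $f(t)=t^{-\gamma}-t^p$ with $\gamma>0$ and $0\le p\le1$. The solutions of \eqref{P} that are bounded on some strip $\{0<x_N<b\}$ are exactly the functions $\phi_E(x_N)$ with $E\ge0$. If $p=1$, there are also solutions that are not one-dimensional.
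\end{cor}

Let us recall what was known. For $t^{-\gamma}$ the boundedness assumption was removed in \cite{MMS2}, and cones are treated in \cite{GLZ}. Positive nonincreasing $f$ are covered by \cite{PV,Le}. Le \cite{Le} also treats positive singular $f$ that are nonincreasing and comparable to $t^{-\gamma}$ at infinity. In these half-space results the solutions grow at most linearly.

For regular $f$, Berestycki, Caffarelli and Nirenberg \cite{BCN1,BCN2} proved the symmetry of bounded solutions when $f(\sup u)\le0$ or the dimension is low, and conjectured it in general. Bounded solutions with $f\ge0$ and $N\le11$ are treated in \cite{DF}. For unbounded solutions there are results when $f(t)t^{-(N+2)/(N-2)}$ is nonincreasing \cite{BCN1}, when $f\ge0$ is convex with $f(0)=0$ \cite{DSS}, and when $f$ is at least linear at infinity and the dimension is restricted \cite{BF}. General $f$ are allowed in \cite{FS}, where $N=2$ and the gradient is bounded. Beuvin and Farina \cite{BF} ask for general assumptions on a solution that ensure its symmetry. Theorem \ref{main} shows that {\bf(hp)} is such an assumption, and to our knowledge it is new even in the plane. We do not know whether the conditions at infinity can be omitted altogether.

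The substance of the proof concerns unbounded solutions, whose gradient may be unbounded too. We take the least $E\ge F^*$ such that $u\le\phi_E(x_N)$ and prove that
\[
\tfrac12|\nabla u|^2+F(u)\le E .
\]
This extends to unbounded solutions the estimates of Modica \cite{Mo} and of Farina and Valdinoci \cite{FV}. We then study the vertical gap between the level sets of $u$ and those of $\phi_E$. It obeys a Harnack principle on a horizontal scale determined by $f$, which can be much shorter than the height. As a result, a gap that is positive at one point is uniformly positive, and this contradicts the choice of $E$.

Section \ref{sec2} disposes of bounded solutions and of case (A). Section \ref{sec3} contains the gradient estimates, and Section \ref{sec4} the symmetry of unbounded solutions. The profiles are listed in Section \ref{sec5}, and Section \ref{sec6} assembles the proof.

\section{Monotonicity and bounded solutions}\label{sec2}

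\begin{defn}
We write $\Sigma_{(a,b)}=\{a<x_N<b\}$ and $n=N-1$. Balls of $\R^n$ are denoted by $B'_\rho(x')$, or by $B'_\rho$ if $x'=0$. Subscripts denote partial derivatives, and $\nabla'$ is the gradient in $x'$.
\end{defn}

Until the end of Section \ref{sec4}, $u$ solves \eqref{P} and satisfies {\bf(hp)}. The constants $c,C>0$ may depend on $N$, $f$ and $u$. We use three known facts.
\begin{itemize}
\item $u_N>0$ in $\Rn$. This is \cite[Theorem 1]{Le} in case (S) and \cite[Theorem 3.1]{Fa} in case (R).
\item $u\to0$ uniformly as $x_N\to0$. See \cite[Section 2]{Le} in case (S); in case (R) it follows from boundary estimates.
\item In case (S), $\inf_{\{x_N\ge a\}}u>0$ for every $a>0$, even without {\bf(hp)} \cite[Section 2]{Le}.
\end{itemize}
Hence $u\in W^{3,2}_{loc}$, and $u$ is bounded in $C^{2,\alpha}(\Sigma_{(a,b)})$ for $0<a<b$, where $a=0$ is allowed in case (R). Every sequence of horizontal translates of $u$ has a subsequence that converges in $C^0_{loc}(\overline{\Rn})\cap C^2_{loc}(\Rn)$. The limit is a solution satisfying {\bf(hp)} or, in case (R) only, zero. In particular, in case (S),
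\begin{equation}\label{hopf}
\inf_{x'}u_N(x',1)>0 .
\end{equation}

Set $U(s)=\sup_{x'}u(x',s)$. This function is nondecreasing and locally Lipschitz in $(0,\infty)$, and $U(0^+)=0$.

\begin{lem}\label{lemU}
The function $\mathcal E=\frac12(U')^2+F(U)$ is nondecreasing. If $E>\lim_{s\to\infty}\mathcal E(s)$, then $H_E(u)\le x_N$ in $\Rn$.
\end{lem}

\begin{proof}
Given $s>0$, some limit $u^*$ of horizontal translates satisfies $u^*\le U(x_N)$ with equality at $(0,s)$. At this point $u^*_{NN}\ge-f(U(s))$. Thus $U''\ge-f(U)$ in the viscosity sense, hence in distributions. Since $U'\ge0$, $\mathcal E$ is nondecreasing. If $E>\sup\mathcal E$, then $(H_E(U))'\le1$.
\end{proof}

Let $\mu=\sup u\in(0,+\infty]$ and consider the property
\begin{equation}\label{balls}
\text{for every $t<\mu$, the set $\{u>t\}$ contains arbitrarily large balls.}
\end{equation}
The next lemma adapts the sliding of radial subsolutions used in \cite{CS,BCN1}.

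\begin{lem}\label{slide}
Assume \eqref{balls}. Then $e:=\sup_{(0,\mu)}F$ is finite. If moreover $H_E(u)\le x_N$ for every $E>e$, then $u$ depends only on $x_N$.
\end{lem}

\begin{proof}
Suppose that $e=+\infty$, or that $e$ is finite and the additional assumption holds. We first check that
\begin{equation}\label{record}
\sup_{(0,\tau)}F<e\qquad\text{for every }\tau\in(0,\mu).
\end{equation}
This is clear if $e=+\infty$. Otherwise monotone convergence gives $H_e(u)\le x_N$, so $(e-F)^{-1/2}$ is integrable on $(0,\tau)$ for all $\tau<\mu$. Suppose that $F(t)=e$ at some $t\in[0,\mu)$; the value $t=0$ is possible only in case (R). Then $f(t)=0$, so $e-F$ vanishes at least quadratically at $t$. This contradicts the integrability.

Fix $\tau\in(0,\mu)$ and $\lambda>0$. By Sard's theorem, $F$ has regular values $E\in(\sup_{(0,\tau)}F,e)$ arbitrarily close to $e$. Take one, and let $t=\mu_E\in(\tau,\mu)$, so that $f(t)>0$. Choose $t_1\in[0,\tau)$ such that $u>t_1$ in $\{x_N>\lambda\}$ and $f$ is Lipschitz on $[t_1,t]$. Let
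\[
\varphi''+\kappa\varphi'+f(\varphi)=0,\qquad\varphi(0)=t,\quad\varphi'(0)=0 .
\]
For $\kappa=0$, the function $\varphi$ decreases and reaches $\tau$ and $t_1$ with nonzero slope, at points $a<b$ with $b-a<H_E(\tau)+\lambda$. The same holds for a small $\kappa>0$, which we fix.

With $\rho=n/\kappa$, the function $\varphi((|x-y|-\rho)^+)$ is a $C^{1,1}$ subsolution in $B_{\rho+b}(y)$. If $y_N>\rho+b+\lambda$, it is smaller than $u$ on the boundary of this ball. By \eqref{balls}, it is smaller than $u$ in the whole ball for one such $y$. Moving $y$ and using the strong maximum principle, we get the same for all such $y$. So $u\ge\tau$ for $x_N>H_E(\tau)+2\lambda$.

Let $\lambda\to0$ and $E\to e$. If $e=+\infty$ we obtain $u\ge\tau$ in $\Rn$, which is absurd. Otherwise we obtain $H_e(u)\ge x_N$, and so $H_e(u)=x_N$.
\end{proof}

To obtain \eqref{balls} we use the equation for a quotient of derivatives, which goes back to \cite{BCN2}. We compare the constant in its Caccioppoli inequality with the constant in a Hardy inequality along the level curves of $u$.

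\begin{prop}\label{cone}
Assume that $\int_{B_\rho\cap\{x_N>1\}}|\nabla u|^2\le C\rho^N$ for all $\rho$. Then $u_N\ge\eps|\nabla'u|$ in $\{x_N>1\}$ for some $\eps>0$, and \eqref{balls} holds.
\end{prop}

\begin{proof}
Let $a=1$ in case (S) and $a=0$ in case (R). Let $e_1$ be any horizontal direction and set
\[
\Omega=\{x_N>a,\ u_N<\eps u_1\}.
\]
For small $\eps$, the closure of $\Omega$ does not meet $\{x_N=a\}$, by \eqref{hopf} or by Hopf's lemma. On $\overline\Omega$ we have $u_1>0$. Set $\sigma=u_N/u_1\in(0,\eps]$ and $X=e_N-\sigma e_1$. Then
\begin{equation}\label{two}
\dv(u_1^2\nabla\sigma)=0,\qquad\dv(u_1^2X)=u_1^2\sigma_1 .
\end{equation}
Let $\psi=1-\sigma/\eps\in[0,1)$, which vanishes on $\partial\Omega$. Let $g=\psi^k$ with $k\ge1$, let $\ell=1+x_N+\eps|x'|$, and let $\alpha=N+1$. Define
\[
I=\int_\Omega u_1^2|\nabla g|^2\ell^{-\alpha},\qquad J=\int_\Omega u_1^2g^2\ell^{-\alpha-2}.
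\]
Since $\int_\Omega u_1^2\ell^{-\alpha}<\infty$, we have $J<\infty$, and cut-offs at infinity produce errors that tend to zero in the next two computations.

Test the first equation in \eqref{two} with $\psi^{2k-1}\ell^{-\alpha}$ times the square of a cut-off. We find that $I$ is finite and that
\[
\Big(2-\frac1k\Big)I=\alpha\int_\Omega u_1^2\,g\,\nabla g\cdot\nabla\ell\;\ell^{-\alpha-1}\le\alpha(1+\eps)\sqrt{IJ}.
\]
Test the second one with $g^2\ell^{-\alpha-1}$. Since $X\cdot\nabla\ell\ge1-\eps^2$ and $g|\nabla\sigma|\le\eps|\nabla g|$,
\[
(\alpha+1)(1-\eps^2)J\le\int_\Omega u_1^2\,(2gX\cdot\nabla g+g^2\sigma_1)\,\ell^{-\alpha-1}\le(2+3\eps)\sqrt{IJ}.
\]
If $\Omega\ne\emptyset$, then $I,J>0$, and multiplying the two inequalities gives
\[
(2-1/k)(\alpha+1)(1-\eps^2)\le\alpha(1+\eps)(2+3\eps).
\]
This is false for $k$ large and $\eps$ small, independently of $e_1$. So $\Omega$ is empty. It follows that $\{u>t\}$ contains an open cone for every $t<\mu$.
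\end{proof}

\begin{prop}\label{bounded}
If $u$ is bounded, then it depends only on $x_N$.
\end{prop}

\begin{proof}
The gradient is bounded in $\{x_N>1\}$, so Proposition \ref{cone} gives \eqref{balls}. Since $U$ is bounded, $\mathcal E\to F(\mu)$ at infinity. By Lemma \ref{lemU}, $F\le F(\mu)$ on $(0,\mu)$, and $H_E(u)\le x_N$ for all $E>F(\mu)$. Now apply Lemma \ref{slide}.
\end{proof}

\begin{prop}\label{caseA}
Under {\rm(A)}, $u$ is bounded.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{slide}, \eqref{balls} fails. So there are $t$ and $\rho$ such that every ball of radius $\rho$ in $\Rn$ meets $\{u\le t\}$. The function $v=1+u$ satisfies $\Delta v\le Cv$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, $\int_{B_2(y)}v\le C$ whenever $y_N$ is large. We show that $\int_{B_1(y)}|\nabla u|^2\le C$ for these $y$. Then Proposition \ref{cone} gives \eqref{balls}, a contradiction. The estimate is a variant of one in \cite{CFRS}.

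Let $q=|\nabla u|$ and $\nu=\nabla u/q$. Since $u_N>0$, the solution is stable. It therefore satisfies the Sternberg--Zumbrun inequality \cite{SZ}
\[
\int q^2|\nabla\nu|^2\xi^2\le\int q^2|\nabla\xi|^2,\qquad\xi\in C^1_c(\Rn).
\]
Moreover
\[
\dv(q\nabla u)=2q\Delta u-q^2\dv\nu\le C(qv+q^2|\nabla\nu|).
\]
Let $\zeta$ be a cut-off between $B_1(y)$ and $B_2(y)$, let $b=1/(4N)$, and let $k$ be large. Set
\[
I=\int v^{2+2b}\zeta^{2k-6},\qquad J=\int q^3v^{-1-b}\zeta^{2k}.
\]
Testing the last inequality with $v^{-b}\zeta^{2k}$ gives $J\le C\int(q^2+v^2)\zeta^{2k-2}$. By H\"older's inequality, $\int q^2\zeta^{2k-2}\le J^{2/3}I^{1/3}$. Hence $J\le CI$ and $\int q^2\zeta^{2k-2}\le CI$. Sobolev's inequality then yields $\|v\zeta^{k-1}\|_{2\chi}^2\le CI$, where $\chi=N/(N-1)$.

The number $\vartheta=(1+2b)/(2\chi-1)$ satisfies $\vartheta\chi<1$. So, for $k$ large,
\[
I\le\Big(\int_{B_2(y)}v\Big)^{1-\vartheta}\Big(\int v^{2\chi}\zeta^{(2k-6)/\vartheta}\Big)^{\vartheta}\le CI^{\vartheta\chi}.
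\]
Thus $I\le C$.
\end{proof}

\section{Asymptotic analysis and gradient estimates}\label{sec3}

In this section and the next one, (B) holds and $u$ is unbounded. Let
\[
P=\tfrac12|\nabla u|^2+F(u).
\]
Then $\Delta P=|D^2u|^2-f(u)^2$ is locally H\"older continuous, so $P\in C^2$. With $\nu=\nabla u/|\nabla u|$ we have $P_\nu=|\nabla u|(u_{\nu\nu}+f(u))$ and $|D^2u|^2\ge u_{\nu\nu}^2+(\Delta u-u_{\nu\nu})^2/n$. Therefore
\begin{equation}\label{Pineq}
\Delta P\ge\Big(1+\frac1n\Big)\frac{P_\nu^2}{|\nabla u|^2}-2f(u)\frac{P_\nu}{|\nabla u|}.
\end{equation}
The same holds for limits of translates of $u$, wherever their gradient is not zero. We begin with a rough bound.

\begin{lem}\label{rough}
There is a continuous nondecreasing function $\Gamma>0$ on $[0,\infty)$, with $\Gamma^2\ge2W$ on $[1,\infty)$, such that
\[
|\nabla u|\le\Gamma(u)\quad\text{in }\{x_N>1\},\qquad\int^\infty\frac{dt}{\Gamma(t)}=\infty .
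\]
\end{lem}

\begin{proof}
We take $\Gamma(t)=C\big(1+t+\overline W(t)^{1/2}\big)$, where $\overline W(t)$ is the maximum of $W$ on $[1,\max\{1,t\}]$.

\emph{Divergence of the integral.} If $W$ is unbounded on $[1,\infty)$, then $W\to\infty$ by (B), and Lemma \ref{lemU} gives $(U')^2\ge W(U)$ for large $s$. Since $U$ is finite for every $s$, we get
\begin{equation}\label{KO}
\int^\infty W^{-1/2}\,dt=\infty .
\end{equation}
This is also true if $W$ is bounded. As $\overline W\le CW$ on $[1,\infty)$, the numbers $a_j=2^j\,\overline W(2^j)^{-1/2}$ have infinite sum. So do the numbers $a_j/(1+a_j)$, and hence $\int^\infty dt/\Gamma=\infty$.

\emph{A family of barriers.} Add a constant to $u$ and translate $f$ and $F$ accordingly. We may thus suppose, for the rest of this proof, that $u\ge1$ in $\{x_N\ge1\}$ and that $f$ is locally Lipschitz on $[1,\infty)$. On this interval $f^+\le Ct+f_1$, with $f_1\ge0$ continuous and integrable. Fix $\delta>0$ so small that $\omega(t)=1-\delta\int_1^tf_1\ge3/4$. Define $q(t,\kappa)$ by
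\[
q_t=\kappa\omega-f/q,\qquad q(1,\kappa)=\kappa .
\]
Then $q_{\kappa t}=\omega+fq_\kappa/q^2$, so $q_\kappa>0$. If $\kappa_0$ is large and $\kappa\ge\kappa_0$, we claim that
\begin{equation}\label{qest}
q\ge\tfrac23\kappa t,\qquad q_\kappa\le2t\qquad\text{for all }t\ge1 .
\end{equation}
Indeed, as long as these inequalities hold, the equations improve them to $q\ge\frac34\kappa t-Ct/\kappa$ and $q_\kappa\le t+Ct/\kappa^2$.

The function $\psi=q^2/2+F$ satisfies $\psi_t=\kappa\omega q$ and
\[
\psi_{\kappa\kappa t}=\omega(2q_\kappa+\kappa q_{\kappa\kappa})\le4t+\frac3{2t}\,\psi_{\kappa\kappa}^+ .
\]
Hence $\psi_{\kappa\kappa}\le8t^2$, and \eqref{qest} gives
\begin{equation}\label{psiest}
0<\psi_\kappa\le3q^2/\kappa,\qquad0<\psi_{t\kappa}\le4q,\qquad\psi_{\kappa\kappa}\le18q^2/\kappa^2 .
\end{equation}

\emph{Sweeping.} Enlarge $\kappa_0$ so that $\frac23\kappa_0>1+\sup_{\Sigma_{(1,2)}}|\nabla u|$. For $b>2$ and $A\ge1$ let
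\[
\kappa(x_N)=\lambda+\frac A{b-x_N},\qquad\text{so that}\quad0<\kappa'\le\frac{\kappa^2}A,\quad\kappa''\le\frac{2\kappa^3}{A^2}.
\]
Since $\nabla u$ is bounded in $\Sigma_{(1,b)}$, there is a least $\lambda\ge\kappa_0$ such that $|\nabla u|\le q(u,\kappa(x_N))$ in this strip.

Suppose that $\lambda>\kappa_0$. The points where the inequality fails for slightly smaller $\lambda$ stay away from $\{x_N=1\}$ and $\{x_N=b\}$. So, for a limit of horizontal translates, $P\le\psi(u,\kappa(x_N))$ with equality at an interior point. At that point $|\nabla u|=q$ and $\nu_N\ge0$, and we have
\[
P_\nu=\kappa\omega q^2+qq_\kappa\kappa'\nu_N\ge\kappa\omega q^2 .
\]
By \eqref{psiest},
\begin{align*}
\Delta P&\le\psi_{tt}q^2-f\psi_t+\tfrac CA\kappa^2q^2\\
&=\kappa^2\omega^2q^2-2\kappa\omega fq-\delta f_1\kappa q^3+\tfrac CA\kappa^2q^2 .
\end{align*}
Comparing with \eqref{Pineq} and using \eqref{qest}, we find
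\[
\frac1n\kappa^2\omega^2q^2+\delta f_1\kappa q^3\le\frac CA\kappa^2(q^2+uf^+)\le\frac CA(\kappa^2q^2+f_1\kappa q^3).
\]
This is impossible if $A$ is large, independently of $b$.

Hence $\lambda=\kappa_0$, and letting $b\to\infty$ gives $|\nabla u|\le q(u,\kappa_0)$. Finally, $q(\cdot,\kappa_0)$ satisfies $q^2/2\le C+W+\kappa_0\int_1^tq$. Taking the maximum over $[1,t]$ gives the required bound.
\end{proof}

The function $\int_0^udt/\Gamma$ is therefore $1$-Lipschitz in $\{x_N>1\}$. This has two consequences. First, \eqref{balls} holds. Second, if $u(y_j)$ is bounded and $y_{j,N}\to\infty$, then a subsequence of $u(y_j+\cdot)$ converges in $C^2_{loc}(\R^N)$.

\begin{lem}\label{riccati}
There are $t_1$ and $E_1>F^*$ such that $P<E_1$ in $\{u\ge t_1\}$ and $H_{E_1}(u)\le x_N$ in $\Rn$.
\end{lem}

\begin{proof}
For $t>1+U(2)$ define the upper semicontinuous function
\[
Q(t)=\max\Big\{F^*+1,\ \lim_{\delta\to0}\ \sup_{\{|u-t|<\delta\}}P\Big\}.
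\]
By Lemma \ref{rough}, $q:=\sqrt{2(Q-F)}\le\Gamma$. We claim that, in the viscosity sense,
\begin{equation}\label{Qineq}
q^2Q''\ge\Big(1+\frac1n\Big)(Q')^2-fQ' .
\end{equation}
Let $\psi\in C^2$ touch $Q$ from above at $t$. If $Q(t)=F^*+1$, then $\psi$ has a local minimum at $t$, and the inequality holds. Otherwise some limit of translates of $u$ satisfies $P\le\psi(u)$ near a point where $u=t$ and equality holds. At that point $P_\nu=q\psi'$ and $\Delta P\le q^2\psi''-f\psi'$, so \eqref{Pineq} gives the claim.

The right-hand side of \eqref{Qineq} is at least $-f^2/4$. Hence $Q$ is locally semiconvex, \eqref{Qineq} holds almost everywhere, and the singular part of $Q''$ is nonnegative. It follows that $\kappa=Q'/q$ satisfies
\[
\kappa'\ge\frac{\kappa^2}{nq}\qquad\text{in the sense of measures.}
\]
If $\kappa$ were positive somewhere, integration would give $\int^\infty dt/q<\infty$. This contradicts Lemma \ref{rough}. So $Q$ is nonincreasing, and $P$ is bounded above in $\{u\ge t_1\}$ for some $t_1$.

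In the proof of Lemma \ref{lemU}, $U'(s)=u^*_N(0,s)$ for almost every $s$. Hence $\mathcal E$ is bounded above too, and that lemma completes the proof.
\end{proof}

We can now define
\begin{equation}\label{defE}
E=\inf\{E'>F^*:\ H_{E'}(u)\le x_N\text{ in }\Rn\}.
\end{equation}
If $E=F^*$, then $u$ depends only on $x_N$ by Lemma \ref{slide}. So we assume from now on that $E>F^*$. We set $w=H_E(u)$, and note that $w\le x_N$. The sharp estimate comes from a two-point function of the type used in \cite{AX}. This avoids any analysis of $P$ at the singular boundary.

\begin{prop}\label{modica}
We have $|\nabla w|\le1$, that is, $P\le E$ in $\Rn$.
\end{prop}

\begin{proof}
Let $k(t)=1+e^{-t}$. For small $\delta>0$ define $q(t)>0$ by
\[
\big(q^2/2+F\big)'=\delta kq,\qquad q(1)^2/2+F(1)=E .
\]
For $t\ge1$ we have $q^2\ge2(E-F)$, and $q^2/2+F\to\infty$. For $t<1$ we have $\int_t^1\sqrt{E-F}\le C(E-F(t))$, because $f$ is bounded below in $(0,1)$ and $E>F^*$. So $q$ is defined on $(0,1]$, where
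\[
2(1-C\delta)(E-F)\le q^2\le2(E-F).
\]
Thus $\tilde w=\int_0^udt/q$ satisfies $\tilde w\le x_N+C_1\delta$, and $\tilde w\to w$ as $\delta\to0$. By Lemma \ref{riccati}, $|\nabla\tilde w|\le1$ in $\{u\ge t_2\}$ for some $t_2$. Also
\begin{equation}\label{lap}
\Delta\tilde w=-\frac fq-q'|\nabla\tilde w|^2=-\delta k(u)\qquad\text{wherever }|\nabla\tilde w|=1 .
\end{equation}
It suffices to prove that
\[
\Theta(x,y):=\tilde w(y)-\tilde w(x)-|x-y|\le C_1\delta .
\]

Suppose that $\sup\Theta>C_1\delta$. Moving $y$ towards $x$ does not decrease $\Theta$ as long as $u(y)\ge t_2$. So there is a maximizing sequence with $u(y_j)\le t_2$, and then $|x_j-y_j|$ is bounded. Passing to a subsequence, we translate by $(y_j',0)$ if $y_{j,N}$ is bounded, and by $y_j$ if $y_{j,N}\to\infty$. We obtain a limit solution, in $\Rn$ or in $\R^N$, for which $\Theta$ attains its supremum at some $(x,y)$.

Here $u(y)>u(x)$, so the limit is not zero and is positive in the interior. The point $x$ is not on $\partial\Rn$, since otherwise $\Theta(x,y)\le y_N+C_1\delta-|x-y|\le C_1\delta$. Hence
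\[
\nabla\tilde w(x)=\nabla\tilde w(y)=\frac{y-x}{|y-x|}.
\]
Translating $x$ and $y$ together gives $\Delta\tilde w(y)\le\Delta\tilde w(x)$. By \eqref{lap} this means $k(u(y))\ge k(u(x))$, but $k$ is strictly decreasing.
\end{proof}

\section{1-D symmetry of unbounded solutions}\label{sec4}

By \eqref{KO}, $\phi=\phi_E$ is defined on $[0,\infty)$. The weight $m=(\phi')^2=2(E-F(\phi))$ satisfies
\begin{equation}\label{m}
m\ge m_0:=2(E-F^*)>0,\qquad m(s)\le Cm(s')\quad\text{for }1\le s\le s' .
\end{equation}
We set
\[
z(s)=\int_0^s\frac1m,\quad M(s)=\int_1^sm,\quad T(s)=\int_1^s\frac Mm,\quad R(s)=\sqrt{T(s)+sz(s)} .
\]
The length $R(s)$ is the horizontal scale attached to the level $\{w=s\}$. By \eqref{m}, $T=\int_1^sMM'/m^2\ge cM^2/m^2$. In the same way we get, for $s\ge2$,
\begin{equation}\label{scales}
(T')^2\le CT,\quad T'\le Cs,\quad sz'\le Cz,\quad cz\le R\le Cs,\quad0<R'\le C .
\end{equation}
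In particular, $z$ and $R$ change by bounded factors when $s$ increases by a bounded multiple of $R(s)$. Moreover, for each fixed $s_*\in(0,1)$, and for $s_*=0$ in case (R),
\begin{equation}\label{green}
\int_{s_*}^S\frac1{m(s)}\Big(\int_{s_*}^sm\Big)ds\le T(S)+C(s_*)z(S)\le R(S)^2\quad\text{for large }S .
\end{equation}

Our aim is to prove that $Z=x_N-w\ge0$ vanishes. By Proposition \ref{modica}, $0<w_N\le1$, so $Z_N\ge0$. We describe the level sets by
\[
h(x',s)=\sup\{x_N:w(x',x_N)\le s\}\in[s,+\infty],\qquad Y(x',s)=h(x',s)-s .
\]
The function $Y$ is continuous with values in $[0,+\infty]$. It is nondecreasing in $s$, and $Y(x',w(x))=Z(x)$.

The field $\big(\frac12|\nabla u|^2+E-F(u)\big)e_N-u_N\nabla u$ is divergence free. In terms of $Z$, this reads
\begin{equation}\label{eqZ}
\dv\big(m(w)\mathcal A\big)=0,\qquad\mathcal A=w_N\nabla Z+\tfrac12|\nabla Z|^2e_N .
\end{equation}
A direct computation gives
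\begin{equation}\label{struct}
\begin{gathered}
\mathcal A\cdot\nabla Z=\tfrac12(1+w_N)|\nabla Z|^2,\qquad|\mathcal A|\le2|\nabla Z|,\\
0\le\mathcal A\cdot\nabla w=\tfrac12w_N(1-|\nabla w|^2)\le Z_N .
\end{gathered}
\end{equation}

The first lemma carries information from high levels down to all levels.

\begin{lem}\label{barrier}
Let $L=\sqrt{288n}$. There is $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$ and $x_0'\in\R^n$.
\begin{itemize}
\item[(i)] If $Y(\cdot,S)\ge3\eps z(S)$ in $B'_{LR(S)}(x_0')$ along a sequence $S\to\infty$, then $Y(x_0',s)\ge\eps z(s)$ for all $s$.
\item[(ii)] If $Y(\cdot,S)\le\frac12\eps z(S)$ in $B'_{LR(S)}(x_0')$ along a sequence $S\to\infty$, then $Y(x_0',s)\le2\eps z(s)$ for all $s$.
\end{itemize}
\end{lem}

\begin{proof}
We may take $x_0'=0$. In case (R) let $s_*=0$. In case (S) let $s_*>0$ be small, with $z(s_*)\le z(1)/8$. The number $\tau=\sup Y(\cdot,s_*)$ is zero in case (R), and tends to zero with $s_*$ in case (S). For large $S$ in the sequence, put
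\[
R=R(S),\qquad\theta=\eps z(S),\qquad\rho=\frac{32nR^2}\theta\ge\frac{32nS}\eps,\qquad\kappa=\frac{2n}\rho .
\]
For each choice of sign, define $D$, $r$ and $d$ on $[s_*,S]$ by
\[
D'=\pm\kappa mr,\quad D(s_*)=\eps,\qquad r=\sqrt{1-2D/m},\qquad d(s)=s_*+\int_{s_*}^s\frac1r .
\]
As long as $|D|\le m/4$, we have $|D-\eps|\le2\kappa\int_{s_*}^sm$. By \eqref{scales}, this gives $|D|/m\le C\eps$ for large $S$, with $C$ independent of $s_*$. So, if $\eps_0$ is small, $|D|\le m/4$ on all of $[s_*,S]$. Hence $D/m\le d'-1\le2|D|/m$. Since $2\kappa R^2=\theta/8$, \eqref{green} yields
\begin{equation}\label{d}
-\tfrac18\theta\le d(s)-s\le3\theta,\qquad d(S)-S\ge\tfrac34\theta .
\end{equation}
For fixed $s$, the difference $d(s)-s$ converges as $S\to\infty$ to a number between $\eps(z(s)-z(s_*))$ and $2\eps z(s)$. For small $\eps_0$ we also have $d<\rho/2$ and $LR<\rho/2$.

Define $\varphi_\pm$ by $\varphi_\pm(d(s))=\phi(s)$. Then $\frac12(\varphi_\pm')^2+F(\varphi_\pm)=E-D$, so
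\[
\varphi_\pm''\pm\kappa\varphi_\pm'+f(\varphi_\pm)=0,\qquad\varphi_\pm'>0 .
\]
It follows that $\varphi_+(|x+\rho e_N|-\rho)$ is a strict supersolution and that $\varphi_-(\rho-|x-(\rho+\tau)e_N|)$ is a strict subsolution. Where these functions increase with $x_N$, their level sets at the value $\phi(s)$ are the graphs of
\begin{align*}
h_+(x',s)&=\sqrt{(\rho+d)^2-|x'|^2}-\rho\ \le\ d-\frac{|x'|^2}{3\rho},\\
h_-(x',s)&=\tau+\rho-\sqrt{(\rho-d)^2-|x'|^2}\ \ge\ \tau+d+\frac{|x'|^2}{2\rho}.
\end{align*}
We compare $h$ with $h_\pm$ on the cylinder $\overline{B'_{LR}}\times[s_*,S]$. Note that $(LR)^2/\rho=9\theta$.

In case (i), \eqref{d} gives $h_+\le s\le h$ on the bottom and on the lateral boundary, and $h_+\le S+3\theta\le h$ on the top. At a negative interior minimum of $h-h_+$, a vertical translate of the strict supersolution would touch $u$ from above. This is impossible, so $Y(0,s)\ge d(s)-s$.

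In case (ii), $Y\le\theta/2$ in the whole cylinder, because $Y$ is monotone in $s$. By \eqref{d} and the definition of $\tau$, we have $h\le h_-$ on the boundary of the cylinder. The same argument gives $Y(0,s)\le\tau+d(s)-s$.

In both cases we let $S\to\infty$ and then, in case (S), $s_*\to0$.
\end{proof}

Next we pass from one point to sets of positive density.

\begin{lem}\label{density}
If $Y\not\equiv0$, there are $\delta>0$ and a sequence $S\to\infty$ along which
\[
\big|\{x'\in B'_{R(S)/\delta}:\ Y(x',S)\ge\delta z(S)\}\big|\ge\delta R(S)^n .
\]
\end{lem}

\begin{proof}
We may assume that $Y(0,\cdot)\not\equiv0$. By Lemma \ref{barrier}(ii),
\begin{equation}\label{V}
V(S):=\sup_{B'_{LR(S)}}Y(\cdot,S)\ge cz(S)\qquad\text{for all large }S .
\end{equation}
If $Y(x',s)\ge K$, then $w(x',s+K)\le s$. By Proposition \ref{modica}, $w\le s+\ell$ within distance $\ell$ of this point. Hence
\begin{equation}\label{spread}
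Y(y',s+\ell)\ge K-\frac{|y'-x'|^2}\ell\qquad\text{for }|y'-x'|\le\ell .
\end{equation}

\emph{Case 1: $T(S)\le Sz(S)$ along a sequence $S\to\infty$.} By \eqref{V} and \eqref{scales}, we can apply \eqref{spread} with $s=\ell=S/2$ and $K=cz(S)\le\ell$. We get $Y(\cdot,S)\ge K/2$ on a ball of radius $\sqrt{K\ell/2}\ge cR(S)$ centred in $B'_{LR(S)}$. This is the conclusion.

\emph{Case 2: $V(S)>R(S)$ along a sequence $S\to\infty$.} We apply \eqref{spread} with $s=S$ and $K=\ell=R(S)$. The conclusion follows at the levels $S+R(S)$.

\emph{Case 3: neither of these.} Then $V\le R\le\sqrt{2T}$ for all large arguments. Define $S_j$ by $T(S_j)=8^j$. Since $\sqrt8<3$, we have $V(S_{j+1})\le3V(S_j)$ for infinitely many $j$. Fix a large such $j$, and write $V=V(S_j)$ and $R=R(S_j)$. Then $2R\le R(S_{j+1})\le4R$, so
\[
Y\le3V\le3R\qquad\text{in }B'_{2LR}\times[0,S_{j+1}].
\]
We run a De Giorgi iteration in which $T$ plays the role of time. For $i\ge0$ define $s_i\in(S_j,S_{j+1}]$, $\rho_i$, $K_i$ and $a_i$ by
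\begin{gather*}
T(s_i)=(1+7\cdot2^{-i})8^j,\qquad\rho_i=(1+2^{-i})LR,\qquad K_i=\tfrac12(1-2^{-i-1})V,\\
a_i=R^{-n}\big|\{Y(\cdot,s_i)>K_i\}\cap B'_{\rho_i}\big| .
\end{gather*}
We have $K_0\ge V(S_{j+1})/12\ge cz(S_{j+1})$. So it suffices to prove that $a_0\ge c$, with $c$ independent of $j$.

Let $v=(Z-K_i)^+$ and $\hat v=(Y-K_i)^+$. Let $\zeta(x')$ be a cut-off between $B'_{\rho_{i+1}}$ and $B'_{\rho_i}$, with $|\nabla\zeta|\le C2^i/R$. Let
\[
\eta(s)=\int_{\max\{s,s_{i+1}\}}^{s_i}\frac1m\quad\text{for }s\le s_i,\qquad\eta(s)=0\quad\text{for }s\ge s_i .
\]
Where $v>0$ we have $x_N\ge V/4\ge c$. So $w\ge s_*$ there, for a fixed $s_*$ as in \eqref{green}, and $v\zeta^2\eta(w)$ has compact support in $\Rn$. Testing \eqref{eqZ} with this function and using \eqref{struct}, we get
\[
\frac12\int m\eta\zeta^2|\nabla v|^2\le\int_{\{w<s_i\}}\zeta^2vv_N+2\int m\eta\,v\zeta\,w_N|\nabla v||\nabla\zeta| .
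\]
The first integral on the right equals $\frac12\int\zeta^2\hat v(x',s_i)^2dx'$. We apply Young's inequality to the second one and change variables by $dx'\,ds=w_N\,dx$. By \eqref{green}, $\int_{s_*}^{s_i}m\eta\le CR^2$. Since $Y$ is monotone in $s$, we obtain
\begin{equation}\label{energy}
\int m\eta\zeta^2|\nabla v|^2dx\le C4^iV^2R^na_i .
\end{equation}

Let $\Psi(t)=t^2/(1+t)$. Since $\nabla'Y=\nabla'Z/w_N$,
\[
\frac{|\nabla Z|^2}{w_N}=w_N(1+|\nabla'Y|^2)+\frac1{w_N}-2\ge2\sqrt{1+|\nabla'Y|^2}-2\ge\Psi(|\nabla'Y|).
\]
By \eqref{scales}, $d(\log M)/dT=(T')^{-2}\ge c/R^2$ on $[S_j,S_{j+1}]$. Therefore
\[
\int_{s_{i+1}}^{s_i}m\eta\,ds=\int_{s_{i+1}}^{s_i}\Big(1-\frac{M(s_{i+1})}{M(s)}\Big)T'(s)\,ds\ge c4^{-i}R^2 .
\]
These two inequalities and \eqref{energy} provide a level $s\in(s_{i+1},s_i)$ at which
\[
\int_{B'_{\rho_{i+1}}}\Psi(|\nabla'\hat v|)\,dx'\le C16^iV^2R^{n-2}a_i .
\]
Now use $t\le\Psi(t)+\sqrt{\Psi(t)}$, the Cauchy--Schwarz inequality and $V\le R$. At the same level,
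\[
\int_{B'_{\rho_{i+1}}}|\nabla'\hat v|\,dx'\le C16^iVR^{n-1}a_i .
\]

Suppose that $a_0$ is small. Since $a_i\le a_0$, the function $\hat v(\cdot,s)$ vanishes on at least half of $B'_{\rho_{i+1}}$. The Sobolev--Poincar\'e inequality gives
\[
2^{-i-3}VR^na_{i+1}\le\int_{B'_{\rho_{i+1}}}\hat v\,dx'\le CRa_i^{1/n}\int_{B'_{\rho_{i+1}}}|\nabla'\hat v|\,dx' .
\]
So $a_{i+1}\le C32^ia_i^{1+1/n}$. If $a_0$ is below a constant independent of $j$, then $a_i\to0$. This means that $Y(\cdot,S_j)\le V/2$ in $B'_{LR}$, which contradicts the definition of $V$.
\end{proof}

\begin{thm}\label{1D}
Under {\rm(B)}, every unbounded solution of \eqref{P} satisfying {\bf(hp)} depends only on $x_N$.
\end{thm}

\begin{proof}
The case $E=F^*$ was settled after \eqref{defE}. Let $E>F^*$ and suppose that $Z\not\equiv0$.

Set $\overline m(s)=\max_{[1,s]}m$ and $\mathcal B=(m/\overline m)(w)\,\mathcal A$. The function $\overline m$ is locally Lipschitz and nondecreasing, and $\mathcal A\cdot\nabla w\ge0$. So \eqref{m}, \eqref{eqZ} and \eqref{struct} give
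\[
\dv\mathcal B\le0,\qquad\mathcal B\cdot\nabla Z\ge c|\nabla Z|^2,\qquad|\mathcal B|\le2|\nabla Z|\qquad\text{in }\{w>1\}.
\]
With $\xi=\nabla Z$, let
\[
\mathsf A=|\xi|^{-2}\big((\mathcal B\cdot\xi)I+\mathcal B\otimes\xi-\xi\otimes\mathcal B\big)
\]
where $w>1$ and $\xi\ne0$, and let $\mathsf A=I$ elsewhere. This matrix is bounded and uniformly elliptic, and $\mathsf A\nabla Z=\mathcal B$ in $\{w>1\}$. If $x_N>K+1$ and $Z\le K$, then $w>1$. Hence, for every $K>0$, the function $\min\{Z,K\}$ is a nonnegative weak supersolution for $\dv(\mathsf A\nabla\,\cdot\,)$ in $\{x_N>K+1\}$.

Take $S$ from Lemma \ref{density}, and put $K=\delta z(S)$ and $S'=S+K+R(S)$. Let $G$ be the set in that lemma. Since $Z_N\ge0$, we have $Z\ge K$ on $G\times[S+K,\infty)$. By \eqref{scales}, $R(S')\le CR(S)$ and $z(S')\le Cz(S)$. We apply the weak Harnack inequality \cite[Theorem 8.18]{GT} along chains of boundedly many balls of radius $R(S)/8$ centred on $\{x_N=S'\}$. It gives
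\[
Y(x',S')\ge Z(x',S')\ge cz(S')\qquad\text{for }|x'|\le2LR(S'),
\]
with $c$ independent of $S$.

Since $R(S')\to\infty$, Lemma \ref{barrier}(i) applies at every $x_0'\in\R^n$ with the same $\eps$, which we take smaller than $m_0/2$. Thus $Y\ge\eps z$ everywhere, and so
\[
x_N\ge w+\eps z(w)\ge\int_0^w\frac{ds}{\sqrt{1-\eps/m(s)}}=H_{E-\eps/2}(u).
\]
As $E-\eps/2>F^*$, this contradicts \eqref{defE}. Hence $w=x_N$.
\end{proof}

\section{ODE analysis}\label{sec5}

It remains to list the solutions of
\begin{equation}\label{ode}
-v''=f(v),\quad v'>0\quad\text{in }(0,\infty),\qquad v(0)=0 .
\end{equation}

\begin{lem}\label{profiles}
The solutions of \eqref{ode} are the functions $\phi_E$ with $E$ admissible. A number $E>F(0^+)$ is admissible if and only if either $\mu_E<\infty$ and $f(\mu_E)=0$, or $\mu_E=\infty$ and $\int^\infty(E-F)^{-1/2}dt=\infty$.
\end{lem}

\begin{proof}
Along a solution, $\frac12(v')^2+F(v)$ equals a constant $E$, and $F(v)<E$. Suppose that $E=F(0^+)$. In case (S) this is impossible, because $F$ increases near zero. In case (R) it gives $v'(0)=0$, hence $v\equiv0$. So $E>F(0^+)$. Integration gives $H_E(v(s))=s$ for all $s>0$, so $E$ is admissible and $v=\phi_E$. The converse follows by differentiation. Finally, if $\mu_E<\infty$, then $(E-F)^{-1/2}$ fails to be integrable at $\mu_E$ exactly when $f(\mu_E)=0$, since $f$ is locally Lipschitz.
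\end{proof}

\section{Conclusion: proofs of Theorem \ref{main} and Corollary \ref{model}}\label{sec6}

\begin{proof}[Proof of Theorem \ref{main}]
If $u$ is bounded, it depends only on $x_N$ by Proposition \ref{bounded}. If $u$ is unbounded, then (A) is excluded by Proposition \ref{caseA}. So (B) holds and Theorem \ref{1D} applies. In both cases $u$ solves \eqref{ode}, and Lemma \ref{profiles} identifies it. Conversely, each $\phi_E(x_N)$ solves \eqref{P} and satisfies {\bf(hp)}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{model}]
Here (S) and (B) hold. For every $a>0$, the solution is bounded away from zero in $\{x_N>a\}$, so $|\Delta(1+u)|\le C(1+u)$ there. By the Harnack inequality, boundedness on one strip implies {\bf(hp)}. The only zero of $f$ is $1$, we have $F^*=F(1)=0$, and $-F(t)\le t^2$ for $t\ge1$. By Lemma \ref{profiles}, the admissible values are the numbers $E\ge0$.

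Let $p=1$. Then $\max\{\phi_0(x_N),x_Ne^{x_1}\}$ is a subsolution and $\phi_0(x_N)+x_Ne^{x_1}$ is a supersolution. Solving between them on an exhaustion of $\Rn$ by relatively compact smooth domains, and passing to the limit, gives a solution of \eqref{P}. It is unbounded on every hyperplane $\{x_N=b\}$ with $b>0$, so it is not one-dimensional.
\end{proof}

\end{document}
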